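\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ques}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\he}{\hookrightarrow_h}
\newcommand{\CC}{\mathfrak C}
\newcommand{\GG}{\mathfrak G}

\begin{document}

\title[A finitely presented common quotient]{A finitely presented common quotient of all hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite finitely presented group which is a quotient of every non--elementary hyperbolic group. It is acylindrically hyperbolic, has property (T), and has non--uniform exponential growth. The main tool is a version of Higman's embedding theorem that preserves hyperbolically embedded subgroups.
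\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group generated by a finite set $S$, and let $B_S(n)$ be the ball of radius $n$ in the word metric. The numbers
$$
\omega(G,S)=\inf_{n\ge 1}|B_S(n)|^{1/n},\qquad
\alpha(G,S)=\inf_{v\in \ell^2(G),\ \|v\|=1}\ \max_{s\in S}\|sv-v\|
$$
detect exponential growth and non--amenability, respectively. We write $\omega(G)$ and $\alpha(G)$ for their infima over all finite generating sets.

\begin{definition}
A group $G$ of exponential growth has {\it non--uniform exponential growth} if $\omega(G)=1$. Following \cite{Os02}, we call $G$ {\it weakly amenable} if $\alpha(G)=0$.
\end{definition}

Neither $\omega$ nor $\alpha$ can increase under passing to a quotient, and many rigidity properties, such as Kazhdan's property (T), are inherited by quotients. Hence a common quotient of a large family of groups combines the extreme features of all its members. Osin applied this principle to hyperbolic groups, using the small cancellation theory of Ol'shanskii \cite{Ol93}.

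\begin{theorem}[Osin \cite{Os02}]\label{osin}
Some infinite periodic group is a quotient of all non--elementary hyperbolic groups. Every common quotient of these groups is weakly amenable and has property (T).
\end{theorem}

This gave one of the first negative answers to Shalom's question \cite{Sh} whether $\alpha(G)>0$ for all non--amenable $G$. Osin also proposed the construction as a way to attack Gromov's question on non--uniform growth, which was then settled by Wilson \cite{Wil} by other means.

Common quotients have since become a standard source of examples. They were used in \cite{ABJ} to obtain groups with very strong fixed point properties. Minasyan and Osin \cite{MO} showed that a common quotient can be kept acylindrically hyperbolic. Recently Sauer and Schesler \cite{SS} used this to construct an acylindrically hyperbolic Kazhdan group of non--uniform exponential growth, answering a question of de la Harpe \cite{Har}.

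All these constructions deal with the members of the family one at a time, and each member contributes new relations. None of them yields a finite presentation. Truncating the presentation loses almost all of the epimorphisms, and embedding the result in a finitely presented group loses their surjectivity. It is thus natural to ask the following.

\begin{ques}\label{q}
Is there a non--trivial finitely presented group onto which every non--elementary hyperbolic group maps?
\end{ques}

As far as we know, no such group has been constructed before. We show that the answer is positive.

\section{Main results}

A group is {\it acylindrically hyperbolic} if it admits a non--elementary acylindrical action on a hyperbolic space \cite{Os16}. Such a group contains non--abelian free subgroups.

\begin{theorem}\label{main}
There exists a finitely presented acylindrically hyperbolic group $P$ which is a quotient of every non--elementary hyperbolic group. Given any finitely presented acylindrically hyperbolic group $H$, one can choose $P$ to be a quotient of $H$ as well.
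\end{theorem}

The first finitely presented group of non--uniform exponential growth was found in \cite{SS}. It is Thompson's group $V$, which is neither Kazhdan nor acylindrically hyperbolic. Adapting the method of that paper, we obtain a group to which the last sentence of Theorem \ref{main} applies.

\begin{theorem}\label{growth}
There exists a finitely presented acylindrically hyperbolic group of non--uniform exponential growth.
\end{theorem}

\begin{corollary}\label{cor}
There exists a $2$--generated, finitely presented, acylindrically hyperbolic group $P$ with the following properties.

1) $P$ has property (T) and is weakly amenable.

2) $P$ has non--uniform exponential growth.

3) Every simplicial action of $P$ on a finite--dimensional contractible simplicial complex has a global fixed point.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the group $H$ from Theorem \ref{growth}. Then $P$ is a quotient of the free group $F_2$, and $\omega(P)\le\omega(H)=1$. Theorem \ref{osin} gives 1). By \cite{ABJ}, for every $n$ there is a non--elementary hyperbolic group all of whose actions on contractible complexes of dimension at most $n$ have a fixed point. This gives 3).
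\end{proof}

Thus the Kazhdan examples of \cite{Os02}, \cite{SS} and \cite{ABJ} have a common finitely presented counterpart. We do not recover the periodicity in Theorem \ref{osin}, and we do not know whether the group in Problem \ref{q} can be chosen periodic or simple.

By \cite{MO}, all finitely presented acylindrically hyperbolic groups have a common acylindrically hyperbolic quotient. In this generality the analogue of Theorem \ref{main} is false.

\begin{proposition}\label{no}
No non--trivial recursively presented group is a quotient of every finitely presented acylindrically hyperbolic group.
\end{proposition}

The difference between the two cases is that hyperbolicity can be certified by an algorithm \cite{Pap}. To exploit this we prove an embedding theorem, which may be of independent interest.

\begin{definition}
A {\it recursive triangular presentation} is a presentation
$$\langle X\mid x_ny_n=z_n,\ n=0,1,2,\ldots\rangle ,$$
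where $n\mapsto(x_n,y_n,z_n)$ is a computable sequence of triples of symbols and $X$ is the set of all symbols that occur. The set $X$ may be infinite.
\end{definition}

The notation $\Phi\he(Q,Y)$ means that the subgroup $\Phi$ is hyperbolically embedded in $Q$ with respect to $Y\subseteq Q$; see Section 3.

\begin{theorem}\label{emb}
Let $Q$ have a recursive triangular presentation with set of generators $X$. Suppose that $\Phi\he(Q,Y)$, where $Y$ contains the image of $X$. Then $Q$ embeds in a finitely presented group in which $\Phi$ is hyperbolically embedded.
\end{theorem}

Higman's theorem \cite{Hig} has refinements in which the embedding is undistorted \cite{Ol97}, preserves asphericity \cite{Sap}, or is malnormal \cite{Wag}. Unlike these, Theorem \ref{emb} requires no new machine. The original theorem is applied to an auxiliary group, which is then placed so that it has bounded orbits in the relevant hyperbolic space.

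Theorem \ref{main} is deduced as follows. We amalgamate all non--elementary hyperbolic groups, taken modulo their finite radicals, along a carefully chosen free subgroup $\Phi$ of rank two. Theorem \ref{emb} places the amalgam in a finitely presented group. Finitely many small cancellation relations then make $\Phi$, and hence every factor, surject.

\section{Hyperbolically embedded subgroups}

Graphs are not assumed to be locally finite. Subsets of groups used as alphabets are assumed to be symmetric and to contain $1$.

\begin{definition}[\cite{DGO}]
Let $\Phi\le G$, and let $Y\subseteq G$ be such that $Y\cup\Phi$ generates $G$. Let $\Gamma(G,Y\sqcup\Phi)$ be the Cayley graph over the disjoint union of the alphabets $Y$ and $\Phi$. A path in it is {\it admissible} if none of its edges labeled by letters of $\Phi$ joins two vertices of $\Phi$. For $h\in\Phi$, let $\ell(h)\in[0,\infty]$ be the least length of an admissible path from $1$ to $h$. We write $\Phi\he(G,Y)$ if $\Gamma(G,Y\sqcup\Phi)$ is hyperbolic and the set $\{h\in\Phi:\ell(h)\le n\}$ is finite for every $n$. We write $\Phi\he G$ if this holds for some $Y$.
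\end{definition}

The next three statements are known.

\begin{lemma}\label{facts}
a) An acylindrically hyperbolic group $G$ has a maximal finite normal subgroup $K(G)$. The group $G/K(G)$ contains hyperbolically embedded free subgroups of every finite rank \cite[Theorem 2.24]{DGO}, \cite[Lemma 5.10]{Hull}.

b) Let $\Phi\he G$. Then $\Phi\cap g^{-1}\Phi g$ is finite for all $g\notin\Phi$, and every hyperbolically embedded subgroup of $\Phi$ is hyperbolically embedded in $G$. If $G$ is finitely generated, then $\Phi$ is finitely generated and undistorted \cite[Section 4]{DGO}.

c) Let $\Phi\he(G,Y)$. There is a constant $C$ such that $\ell(h)\le Cn$ whenever $h\in\Phi$ is joined to $1$ by an admissible concatenation of $n$ geodesics. This is the estimate for an isolated component of a geodesic polygon \cite[Proposition 4.14]{DGO}, \cite[Lemma 2.4]{Os16}.
\end{lemma}

\begin{lemma}[{\cite[Corollary 2.4]{KR}}]\label{KR}
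Let $\Gamma'$ be obtained from a $\delta$--hyperbolic graph $\Gamma$ by adding edges. Suppose that every geodesic of $\Gamma$ between the ends of a new edge has diameter at most $m$ in $\Gamma'$. Then $\Gamma'$ is hyperbolic, with a constant depending only on $\delta$ and $m$.
\end{lemma}

\begin{theorem}[{Hull \cite[Theorems 1.5 and 7.1]{Hull}}]\label{hull}
Suppose that $G$ acts acylindrically on one of its Cayley graphs, and that this graph is hyperbolic. Let $\Phi\le G$ act non--elementarily and normalize no non--trivial finite subgroup. Then for any $t_1,\ldots,t_m\in G$ there is an acylindrically hyperbolic quotient of $G$ in which the image of $\Phi$ contains the images of $t_1,\ldots,t_m$. It is obtained by adding one relator for each $t_i$.
\end{theorem}

The last assertion is contained in the proof given in \cite{Hull}.

\begin{corollary}\label{onto}
Let $G$ be finitely presented and let $\Phi\he G$ be free of rank two. Then $G$ has a finitely presented acylindrically hyperbolic quotient onto which $\Phi$ surjects.
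\end{corollary}

\begin{proof}
Let $f$ belong to a basis of $\Phi$. Then $\langle f\rangle\he\Phi$, and so $\langle f\rangle\he G$. By \cite[Theorem 1.4]{Os16}, $G$ acts acylindrically on a hyperbolic Cayley graph on which $f$ is loxodromic. Since $\Phi$ is not virtually cyclic, its action is non--elementary \cite[Theorem 1.1]{Os16}. A finite subgroup normalized by $\Phi$ is centralized by a finite index subgroup of $\Phi$. By Lemma \ref{facts} b) it lies in $\Phi$, so it is trivial. Now apply Theorem \ref{hull} to a finite generating set of $G$.
\end{proof}

We will enlarge the pair $(G,Y)$ several times. The operations we use are justified by the following lemmas. In the first one, loops and multiple edges are disregarded.

\begin{lemma}\label{clique}
Let a connected graph $\Gamma$ be the union of connected induced subgraphs $\Gamma_v$ indexed by the vertices of a tree. Suppose that

1) for each vertex $p$ of $\Gamma$, the set $\{v:p\in\Gamma_v\}$ spans a subtree;

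2) $\Gamma_v\cap\Gamma_w$ is a complete graph whenever $v$ and $w$ are adjacent;

3) all the $\Gamma_v$ are $\delta$--hyperbolic for the same $\delta$.

\noindent Then $\Gamma$ is hyperbolic.
\end{lemma}

\begin{proof}
Hyperbolicity is equivalent to a linear isoperimetric inequality \cite[III.H.2]{BH}. Thus there is $k=k(\delta)$ such that every closed path of length $n$ in some $\Gamma_v$ can be filled by at most $kn$ cells of perimeter at most $k$. We show by induction that a closed path $c$ of length $n\ge2$ in $\Gamma$ can be filled by at most $3k(n-2)$ such cells. For $n=2$ this is clear.

Let $n\ge3$. If the subtrees associated with the vertices of $c$ pairwise intersect, then they have a common vertex $v$. In this case $c\subseteq\Gamma_v$, and $kn\le3k(n-2)$ cells suffice.

Otherwise the subtrees of two vertices $p,q$ of $c$ are separated by an edge $vw$ of the tree. Each of the two arcs of $c$ between $p$ and $q$ then has an interior vertex in $\Gamma_v\cap\Gamma_w$. These two vertices are equal or adjacent. Cutting $c$ at them gives closed paths of lengths $n_1,n_2$ with $2\le n_i<n$ and $n_1+n_2\le n+2$. Since $(n_1-2)+(n_2-2)\le n-2$, the induction is complete.
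\end{proof}

\begin{lemma}\label{tree}
Let $\Phi\he(G,Y)$.

a) If $K$ is a common subgroup of $G$ and of a group $L$, and $K\subseteq Y$, then $\Phi\he(G\ast_KL,\,Y\cup L)$.

b) If $G'$ is an HNN--extension of $G$ with any number of stable letters $u_j$, and all associated subgroups are contained in $Y$, then $\Phi\he(G',\,Y\cup\{u_j^{\pm1}\})$.
\end{lemma}

\begin{proof}
In case a), the left cosets of $G$ and $L$ span subgraphs of the new Cayley graph, indexed by the vertices of the Bass--Serre tree. They are copies of $\Gamma(G,Y\sqcup\Phi)$ or complete graphs. Adjacent ones meet in a coset of $K$, which spans a complete graph.

In case b), subdivide the Bass--Serre tree. To the midpoint of an edge assign the subgraph spanned by the corresponding two cosets of associated subgroups. It consists of two complete graphs joined by edges labeled by a stable letter, so its diameter is at most $2$. In both cases Lemma \ref{clique} gives hyperbolicity.

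A path that leaves $G$ can return to $G$ only through the coset of an edge group by which it left. Hence each such excursion can be replaced by a single edge labeled by a letter of $Y$. This turns an admissible path from $1$ to $h\in\Phi$ into an admissible path in $\Gamma(G,Y\sqcup\Phi)$, without increasing its length.
\end{proof}

\begin{lemma}\label{amalg}
Let $\Phi\he(G_i,Y_i)$ for $i\in I$. Suppose that the graphs $\Gamma(G_i,Y_i\sqcup\Phi)$ have a common hyperbolicity constant, and that
$$\Omega_n=\bigcup_{i\in I}\{h\in\Phi:\ell_i(h)\le n\}$$
is finite for every $n$, where $\ell_i$ is computed in $G_i$. Let $G$ be the free product of the groups $G_i$ amalgamated along $\Phi$. Then $\Phi\he(G,\bigcup_i Y_i)$.
\end{lemma}

\begin{proof}
Hyperbolicity follows from Lemma \ref{clique}, applied to the cosets of $\Phi$ and of the groups $G_i$.

An admissible path of length at most $n$ from $1$ to $h\in\Phi$ splits into at most $n$ pieces that meet $\Phi$ only at their ends. Consider one of them. Its first edge is labeled by a letter of some $Y_i$. Whenever the piece leaves $G_i$, it does so through a coset $g\Phi\ne\Phi$ with $g\in G_i$, and it returns through the same coset. Replace each such excursion, and each edge inside such a coset, by an edge labeled by a letter of $\Phi$. The result is an admissible path in $\Gamma(G_i,Y_i\sqcup\Phi)$. Hence $h$ is a product of at most $n$ elements of $\Omega_n$.
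\end{proof}

\begin{lemma}\label{cone}
Let $\Phi\he(G,Y)$ and $Y\subseteq Y'\subseteq G$. Suppose that for some $m$, every $y\in Y'$ is joined to $1$ by a path $p_y$ in $\Gamma(G,Y\sqcup\Phi)$ such that

1) $p_y$ is labeled by letters of $Y$ only and is a concatenation of at most $m$ geodesics;

2) $p_y$ has diameter at most $m$ in $\Gamma(G,Y'\sqcup\Phi)$.

\noindent Then $\Phi\he(G,Y')$.
\end{lemma}

\begin{proof}
Any geodesic from $1$ to $y$ lies in a uniformly bounded neighborhood of $p_y$. Thus $\Gamma(G,Y'\sqcup\Phi)$ is hyperbolic by Lemma \ref{KR}. Take an admissible path of length $n$ from $1$ to $h\in\Phi$ in this graph, and replace each edge labeled by $y\in Y'$ with a translate of $p_y$. We obtain an admissible concatenation of at most $mn$ geodesics in $\Gamma(G,Y\sqcup\Phi)$. By Lemma \ref{facts} c), there are only finitely many possibilities for $h$.
\end{proof}

\section{An embedding theorem}

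In this section we prove Theorem \ref{emb}. The idea is to make all relations $x_ny_n=z_n$ conjugate to a single tautology, namely $s\cdot s^{-1}t=t$. The information about $Q$ is then carried by the conjugating elements.

Add to $X$ a symbol $e$, and add the relations $ee=e$, $xe=x$ and $ex=x$ for all $x\in X$. This does not change $Q$. We may therefore assume that these relations are in the list and that $(x_0,y_0,z_0)=(e,e,e)$.

\medskip

\noindent{\it Step 1.} Let $Q_1=Q\ast\langle s\rangle\ast\langle t\rangle$ and $T_n=\langle x_ns,\,z_nt\rangle$. Each $T_n$ is freely generated by the two indicated elements, and $T_0=\langle s,t\rangle$. By Lemma \ref{tree} b), $\Phi\he(Q_1,Y\cup\{s^{\pm1},t^{\pm1}\})$.

Consider a reduced word in $x_ns$ and $z_nt$. Its normal form in $Q_1$ consists of letters $s^{\pm1},t^{\pm1}$, none of which cancel, and of syllables from $Q$. Each syllable is one of
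$$x_n^{\pm1},\qquad z_n^{\pm1},\qquad (x_n^{-1}z_n)^{\pm1}=y_n^{\pm1},$$
so it lies in $Y$. Hence the normal form labels a geodesic that uses no letters of $\Phi$. Every edge of this geodesic labeled by $s^{\pm1}$ or $t^{\pm1}$ has an end in $T_n$, so all its vertices are within distance $1$ of $T_n$. Lemma \ref{cone} gives
$$\Phi\he(Q_1,Y_1),\qquad Y_1=Y\cup\bigcup_{n\ge0}T_n.$$

\noindent{\it Step 2.} Let $Q_2$ be the HNN--extension of $Q_1$ with stable letters $u_1,u_2,\ldots$ and relations
\begin{equation}\label{hnn}
u_nsu_n^{-1}=x_ns,\qquad u_ntu_n^{-1}=z_nt .
\end{equation}
Put $u_0=1$, so that (\ref{hnn}) also holds for $n=0$. Note that (\ref{hnn}) implies
\begin{equation}\label{third}
u_n(s^{-1}t)u_n^{-1}=s^{-1}y_nt.
\end{equation}
The stable letters freely generate a subgroup $U_0$, and $Q_2$ retracts onto $U_0$ by killing $Q_1$. In particular, reduced words in the stable letters label geodesics in $\Gamma(Q_2,(Y_1\cup\{u_n^{\pm1}\})\sqcup\Phi)$. Lemmas \ref{tree} b) and \ref{cone} give
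$$\Phi\he(Q_2,Y_2),\qquad Y_2=Y_1\cup U_0.$$

Define subgroups of $U_0$ by
\begin{gather*}
A_0=\langle u_m^{-1}u_n: x_m=x_n\rangle,\qquad B_0=\langle u_m^{-1}u_n: y_m=y_n\rangle,\\
C_0=\langle u_m^{-1}u_n: z_m=z_n\rangle,
\end{gather*}
where the equalities are equalities of symbols.

\begin{lemma}\label{pres}
$Q_2=\langle U_0,s,t\mid [A_0,s]=[B_0,s^{-1}t]=[C_0,t]=1\rangle$.
\end{lemma}

\begin{proof}
Let $Q_2'$ be the group on the right. By (\ref{hnn}) and (\ref{third}), there is a homomorphism $Q_2'\to Q_2$ that is the identity on $U_0$, $s$ and $t$.

Every symbol occurs in each of the three positions of some triple. Hence the defining relations of $Q_2'$ allow us to define elements $a_x,b_x,c_x\in Q_2'$ for all $x\in X$ by
$$a_{x_n}=u_nsu_n^{-1},\qquad b_{y_n}=u_ns^{-1}tu_n^{-1},\qquad c_{z_n}=u_ntu_n^{-1}.$$
They satisfy $a_{x_n}b_{y_n}=c_{z_n}$ for all $n$. Also $a_e=s$ and $b_e=s^{-1}t$.

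Put $\bar x=a_xs^{-1}$. The triple $(x,e,x)$ gives $c_x=\bar xt$, and then the triple $(e,x,x)$ gives $b_x=s^{-1}\bar xt$. The equality $a_{x_n}b_{y_n}=c_{z_n}$ now reads $\bar x_n\bar y_n=\bar z_n$. Thus $x\mapsto\bar x$ defines a homomorphism $Q\to Q_2'$. It is compatible with (\ref{hnn}), so it extends to a homomorphism $Q_2\to Q_2'$ that is the identity on $U_0$, $s$ and $t$. The two homomorphisms are mutually inverse.
\end{proof}

\noindent{\it Step 3.} We now replace $A_0$, $B_0$, $C_0$ by finitely generated groups. For each $n$, let $m(n)$ be the least index with $x_{m(n)}=x_n$. The elements $u_{m(n)}^{-1}u_n$ with $m(n)<n$ generate $A_0$ and are part of a basis of $U_0$. So we can embed $A_0$ in a free group $A=\langle a_1,a_2\rangle$ by
$$u_{m(n)}^{-1}u_n\mapsto a_1^na_2a_1^{-n}.$$
Embed $B_0$ and $C_0$ in free groups $B$ and $C$ of rank two in the same way. Let $U_1$ be obtained from $U_0$ by amalgamating $A$, $B$, $C$ along $A_0$, $B_0$, $C_0$. Since the sequence of triples is computable, $U_1$ is a countable recursively presented group.

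The elements $s$, $s^{-1}t$, $t$ have infinite order and lie in the kernel of the retraction $Q_2\to U_0$. Therefore $Q_2$ contains the direct products
$$A_0\times\langle s\rangle,\qquad B_0\times\langle s^{-1}t\rangle,\qquad C_0\times\langle t\rangle .$$
They lie in $U_0T_0\subseteq Y_2^2$, and $\Phi\he(Q_2,Y_2^2)$ by Lemma \ref{cone}. Let $Q_3$ be obtained from $Q_2$ by amalgamating $A\times\langle s\rangle$, $B\times\langle s^{-1}t\rangle$ and $C\times\langle t\rangle$ along these three subgroups. Let $Y_3$ be the union of $Y_2^2$ and the three new factors. Applying Lemma \ref{tree} a) three times, we get $\Phi\he(Q_3,Y_3)$. By Lemma \ref{pres},
$$Q_3=\langle U_1,s,t\mid [A,s]=[B,s^{-1}t]=[C,t]=1\rangle .$$

Killing $s$ and $t$ defines a retraction $Q_3\to U_1$. By (\ref{hnn}) it kills $Q$, so it maps $Y_3\cup\Phi$ into $U_0\cup A\cup B\cup C\subseteq Y_3$. Applying the retraction to a geodesic word, we see that every element of $U_1$ is joined to $1$ by a geodesic which lies in $U_1$ and is labeled by letters of $Y_3$. Lemma \ref{cone} gives $\Phi\he(Q_3,Y_3\cup U_1)$.

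\medskip

\noindent{\it Step 4.} A countable recursively presented group embeds in a finitely generated recursively presented group, and hence in a finitely presented one \cite{Hig}, \cite[Ch.~IV]{LS}. Let $U$ be a finitely presented group containing $U_1$, and put
\begin{equation}\label{final}
Q_4=Q_3\ast_{U_1}U=\langle U,s,t\mid [A,s]=[B,s^{-1}t]=[C,t]=1\rangle .
\end{equation}
Each of $A$, $B$, $C$ is generated by two elements, so six commutator relations suffice in (\ref{final}). Thus $Q_4$ is finitely presented. It contains $Q$, and $\Phi\he Q_4$ by Lemma \ref{tree} a). Theorem \ref{emb} is proved. \qed

\section{Common quotients of hyperbolic groups}

From now on $\Phi$ is the free group with basis $f_1,f_2$, and $\|h\|$ denotes the length of $h\in\Phi$ in this basis. We need to embed $\Phi$ hyperbolically in hyperbolic groups with constants that do not depend on the group. The idea of arranging such universal constants comes from \cite{MO}. Here we must also be able to certify them by a finite computation.

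Let $G=\langle S\mid\mathcal R\rangle$ be a finite presentation whose word metric satisfies the four--point condition with constant $\delta\ge1$. Let $M$ be an integer that is at least $100\delta$ and at least the length of every relator. Put
$$X=\{g\in G:|g|_S\le M\}.$$
Every prefix of a relator represents an element of $X$, and so
\begin{equation}\label{tri}
G=\langle X\mid xy=z \text{ for all } x,y,z\in X \text{ such that } xy=z \text{ in } G\rangle .
\end{equation}
Moreover $|g|_X=\lceil |g|_S/M\rceil$. Hence $\Gamma(G,X)$ is hyperbolic with an absolute constant.

Suppose that we are given a homomorphism $\Phi\to G$ satisfying the following condition. We use the same notation for elements of $\Phi$ and their images.

\medskip

\noindent{\bf (A)} We have $M/2\le|f_i|_S\le M$ for $i=1,2$. For any letters $f,f'\in\{f_1^{\pm1},f_2^{\pm1}\}$ with $f'\ne f^{-1}$, we have $|ff'|_S\ge|f|_S+|f'|_S-M/50$.

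\medskip

Let $h_0=1,h_1,h_2,\ldots$ be the prefixes of a reduced word. By (A), the Gromov products $(h_{j-1}|h_{j+1})_{h_j}$ are at most $M/100$. The four--point condition and induction on $j$ give $(1|h_{j+1})_{h_j}\le M/50$. Thus each letter increases the $S$--length by at least $M/2-M/25$, and
\begin{equation}\label{qi}
\|h\|/4\le|h|_S/M\le|h|_X\le\|h\|\qquad\text{for all }h\in\Phi .
\end{equation}
In particular $\Phi$ embeds in $G$, and reduced words label quasi--geodesics in $\Gamma(G,X)$ with absolute constants.

Let $\pi:G\to\Phi$ be a nearest point projection in $\Gamma(G,X)$. By the standard properties of projections to quasi--convex sets, there is an absolute integer constant $R$ with the following properties.

\begin{itemize}
\item If $d_X(p,q)\le1$, then $d_X(\pi(p),\pi(q))\le R$.
\item If $p,q\in g\Phi$ and $d_X(\pi(p),\pi(q))>R$, then all vertices of the path from $\pi(p)$ to $\pi(q)$ in the Cayley tree of $\Phi$ are within $d_X$--distance $R$ of $g\Phi$.
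\end{itemize}

\noindent We fix $R$ once and for all and put $N=8R+9$. Our second condition is the following.

\medskip

\noindent{\bf (B)} If $g\in G$ and $h\in\Phi$ satisfy $|g|_X\le R$, $\|h\|=N$ and $d_X(h,g\Phi)\le R$, then $g\in\Phi$.

\begin{lemma}\label{unif}
Suppose that (A) and (B) hold. Then $\Gamma(G,X\sqcup\Phi)$ is hyperbolic with an absolute constant, and $\|h\|\le N\ell(h)$ for all $h\in\Phi$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{KR}, since $\Phi$ is quasi--convex in $\Gamma(G,X)$ with an absolute constant.

For the second, it suffices to show that $\|\pi(p)^{-1}\pi(q)\|<N$ whenever $p$ and $q$ are the ends of an edge of an admissible path. If the edge is labeled by a letter of $X$, then this length is at most $4R$ by (\ref{qi}).

Otherwise $p$ and $q$ lie in a coset $g\Phi\ne\Phi$. Suppose that $\|\pi(p)^{-1}\pi(q)\|\ge N$. Then $d_X(\pi(p),\pi(q))>R$. Let $h$ be the prefix of $\pi(p)^{-1}\pi(q)$ of length $N$. Both $1$ and $h$ are within distance $R$ of the coset $\pi(p)^{-1}g\Phi\ne\Phi$, which contradicts (B).
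\end{proof}

\begin{lemma}\label{exist}
Let $G$ be a non--elementary hyperbolic group with $K(G)=1$. Then for every sufficiently large $M$ there is a homomorphism $\Phi\to G$ satisfying (A) and (B).
\end{lemma}

\begin{proof}
By Lemma \ref{facts}, $G$ contains a malnormal undistorted free subgroup $F$ with basis $\beta_1,\beta_2,\gamma_1,\gamma_2$. Put
$$f_i=\beta_i^{p_i}\gamma_i\beta_i^{p_i},\qquad i=1,2.$$
As $p_i$ grows, $|f_i|_S$ tends to infinity in bounded steps. Thus for large $M$ we can choose $p_i$ so that $M/2\le|f_i|_S\le M$, and then $p_i\to\infty$ as $M\to\infty$. In this proof distances are measured in $d_S$, and ``bounded'' means bounded independently of $M$.

Reduced words in the basis of $F$ are uniform quasi--geodesics, and a reduced word in $f_1,f_2$ is also reduced in that basis. Hence $|f|_S+|f'|_S-|ff'|_S$ is bounded for letters $f'\ne f^{-1}$. So (A), and therefore (\ref{qi}), holds for large $M$.

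Let $g$ and $h$ be as in (B), and choose $h'\in\Phi$ with $d_S(h,gh')\le RM$. Let $p$ and $p'$ be the paths in the Cayley tree of $F$ from $1$ to $h$ and from $1$ to $h'$. Let $v$ and $w$ be the prefixes of $h$ of lengths $4R+4$ and $4R+5$ in the letters $f_1,f_2$. By (\ref{qi}), $v$ and $w$ are at distance at least $(R+1)M$ from both $1$ and $h$. The quadrilateral with vertices $1,h,gh',g$ is thin, and its sides $[1,g]$ and $[h,gh']$ have length at most $RM$. Hence for large $M$ both $v$ and $w$ are at a bounded distance from $gp'\subseteq gF$.

Since $F$ is quasi--convex and malnormal, bounded neighborhoods of two distinct cosets of $F$ have intersection of bounded diameter. As $d_S(v,w)\ge M/2$, we conclude that $g\in F$ for large $M$. Now $p$ and $gp'$ are geodesics in the Cayley tree of $F$, and $v,w\in p$ are at a bounded distance from $gp'$ in this tree. So for large $M$ the path $gp'$ contains the middle edge of the segment $[v,w]$, which is labeled by some $\gamma_i$.

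Orient this edge so that its label is $\gamma_i$ rather than $\gamma_i^{-1}$. Its origin belongs to $\Phi\beta_i^{p_i}$ because the edge lies on $p$, and to $g\Phi\beta_i^{p_i}$ because it lies on $gp'$. Therefore $g\in\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There is an algorithm which halts exactly on the finite presentations of hyperbolic groups, and then returns a hyperbolicity constant and a solution of the word problem \cite{Pap}. Given this output, a number $M$, and words representing $f_1$ and $f_2$, one can check (A). If (A) holds, one can also check (B), because (\ref{qi}) bounds the lengths of all elements of $\Phi$ that have to be examined. Hence the collections of data satisfying (A) and (B) can be enumerated by an algorithm.

Let $(G_i,X_i)$, $i=1,2,\ldots$, be the resulting groups and generating sets. Each $G_i$ comes with an embedding of $\Phi$ such that $f_1,f_2\in X_i$. For every non--elementary hyperbolic group $G$, the group $G/K(G)$ occurs in this list by Lemma \ref{exist}.

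Let $Q$ be the free product of all the $G_i$ amalgamated along $\Phi$. To present $Q$, take the union of the presentations (\ref{tri}), using common symbols for $f_1$ and $f_2$ and distinct symbols for all other generators. This is a recursive triangular presentation. By Lemmas \ref{unif} and \ref{amalg}, we have $\Phi\he(Q,\bigcup_iX_i)$. Theorem \ref{emb} now provides a finitely presented group $P_0\ge Q$ with $\Phi\he P_0$.

Let $H$ be finitely presented and acylindrically hyperbolic. The group $H/K(H)$ is finitely presented and, by Lemma \ref{facts} a), contains a hyperbolically embedded copy of $\Phi$. The amalgam
$$P_1=P_0\ast_\Phi \big(H/K(H)\big)$$
is finitely presented, and $\Phi\he P_1$ by Lemma \ref{amalg}. By Corollary \ref{onto}, $P_1$ has a finitely presented acylindrically hyperbolic quotient $P$ onto which $\Phi$ surjects. The subgroups $G_i$ and $H/K(H)$ of $P_1$ all contain $\Phi$, so they all surject onto $P$.
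\end{proof}

\begin{proof}[Proof of Proposition \ref{no}]
The Adian--Rabin construction \cite[Ch.~IV, Sec.~4]{LS} gives a computable sequence of finite presentations of groups $H_n$, each trivial or infinite, such that $I=\{n:H_n\ne1\}$ is not recursively enumerable. For $n\in I$ the group $H_n\ast H_n$ is acylindrically hyperbolic. Thus, if $P$ were a group as in the statement, it would be finitely generated, and $I$ would be the set of all $n$ such that $H_n\ast H_n$ maps onto $P$. But the existence of an epimorphism from a finitely presented group onto a finitely generated recursively presented group is confirmed by a finite search. Hence $I$ would be recursively enumerable, a contradiction.
\end{proof}

\section{Non--uniform exponential growth}

Let $\CC=\{0,1\}^{\mathbb N}$. Thompson's group $V$ consists of the homeomorphisms of $\CC$ given by finitely many prefix replacements. It is finitely presented and simple \cite{CFP}. We will use the fact that any two non--empty clopen subsets of $\CC$ are related by a bijection given by finitely many prefix replacements.

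For a non--empty binary word $w$, define $\iota_w:\CC\to\CC$ by $\iota_w(\xi)=w\xi$. Let $\Lambda$ be the graph with vertex set $\{v\circ\iota_0:v\in V\}$, in which two maps are adjacent if their images are disjoint. Every $\iota_w$ is a vertex, and $V$ acts on $\Lambda$ by composition. Let
$$W=\langle \sigma_x,\ x\in\Lambda\mid \sigma_x^2=1,\ [\sigma_x,\sigma_y]=1\text{ for adjacent }x,y\rangle$$
be the corresponding right--angled Coxeter group, and put $H=W\rtimes V$. Theorem \ref{growth} follows from the next three lemmas.

\begin{lemma}
The group $H$ is finitely presented.
\end{lemma}

\begin{proof}
The group $V$ is transitive on the vertices of $\Lambda$. The stabilizer of $\iota_0$ is the pointwise stabilizer of $0\CC$, which is isomorphic to $V$ and so is finitely generated. There are two orbits of oriented edges, according to whether or not the two images cover $\CC$. Thus, as for permutational wreath products \cite{Cor}, a presentation of $H$ is obtained from one of $V$ by adding a single involution $\sigma$. The new relations say that $\sigma$ commutes with the generators of the stabilizer and with two of its own conjugates.
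\end{proof}

The next lemma is proved by a standard argument with strongly separated hyperplanes; compare \cite{CM}.

\begin{lemma}
The group $H$ is acylindrically hyperbolic.
\end{lemma}

\begin{proof}
The Cayley graph of $W$ is the $1$--skeleton of a CAT(0) cube complex on which $H$ acts, and $V$ is the stabilizer of the vertex $1$. Hyperplanes are labeled by vertices of $\Lambda$, and crossing hyperplanes have adjacent labels. Consider the contact graph, whose vertices are the hyperplanes, two of them being adjacent if their carriers meet. It is quasi--isometric to a tree \cite{Hag}. A path in it which joins hyperplanes on different sides of a hyperplane $J$ contains a vertex that equals or crosses $J$.

Choose vertices $x,y$ of $\Lambda$ with images $0\CC\cup10\CC$ and $1\CC$. They are not adjacent and have no common neighbor, and only the identity of $V$ fixes both. Let $J_i$, $i\in\mathbb Z$, be the hyperplanes dual to the consecutive edges of the Cayley line of $\langle\sigma_x,\sigma_y\rangle$, where $J_0$ and $J_1$ are dual to the edges at $1$. They are pairwise disjoint. A hyperplane crossing two of them would cross two consecutive ones, and its label would be a common neighbor of $x$ and $y$. So no hyperplane crosses two of them. It follows that $J_i$ and $J_j$ are at distance $|i-j|$ in the contact graph, and $\sigma_x\sigma_y$ is loxodromic.

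The vertex sets of the carriers of $J_0$ and $J_1$ are the subgroups of $W$ generated by the stars of $x$ and $y$. They meet only in $1$. Hence an element of $H$ preserving both $J_0$ and $J_1$ lies in $V$ and fixes $x$ and $y$, so it is trivial.

Given $r$, let $m\ge r+3$ be even, and let $h\in H$ move $J_{-m}$ and $J_m$ by at most $r$. A path of length at most $r$ from $hJ_{\pm m}$ to $J_{\pm m}$ stays at distance at least $2$ from $hJ_0$ and $hJ_1$. Therefore $hJ_0$ and $hJ_1$, which separate $hJ_{-m}$ from $hJ_m$, also separate $J_{-m}$ from $J_m$. Only finitely many hyperplanes do so, and hence there are only finitely many such $h$. Thus $\sigma_x\sigma_y$ is a loxodromic WPD element. As $H$ is not virtually cyclic, the lemma follows from \cite[Theorem 1.2]{Os16}.
\end{proof}

It remains to find slowly growing generating sets. We follow the approach of Sauer and Schesler \cite{SS} to the group $V$, which in turn rests on the work of Bartholdi and Erschler \cite{BE}.

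Let $\GG=\langle a,b,c,d\rangle$ be the first Grigorchuk group, acting on the binary rooted tree so that $b$, $c$, $d$ fix the ray $1^\infty$. We need two facts about it.

\begin{itemize}
\item The action on the level $L_n=\{0,1\}^n$ is transitive, and the vertices $\rho=1^n$ and $\eta=1^{n-1}0$ are at distance $2^n-1$ in its Schreier graph; see \cite[Section 3]{SS}.
\item Let $\mathcal O$ be the orbit of $1^\infty$. There are constants $C$ and $\beta<1$ such that, for every $m\ge 1$, the ball of radius $2m+1$ in the permutational wreath product $(\mathbb Z/2)\wr_{\mathcal O}\GG$ has at most $\exp(Cm^\beta)$ elements \cite{BE}. Here the generators are $a,b,c,d$ and the lamp at $1^\infty$.
\end{itemize}

\begin{lemma}
We have $\omega(H)=1$.
\end{lemma}

\begin{proof}
Fix $n\ge2$. Map $\GG$ to $V$ by letting $g$ fix $1\CC$ pointwise and send $0l\xi$ to $0g(l)\xi$ for $l\in L_n$. Given pairwise disjoint cylinders, we identify permutations of their addresses with the corresponding elements of $V$. Put
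$$S_1={\rm Sym}\{0\rho0,\ 0\rho1,\ 1\},\qquad S_2={\rm Sym}\{0\eta0,\ 0\eta10,\ 0\eta11\}.$$
Let $\sigma$ be the generator of $W$ corresponding to $\iota_{0\rho0}$, and let
$$\Sigma_n=\{a,b,c,d\}\cup S_1\cup S_2\cup\{\sigma\}.$$

We first show that $\Sigma_n$ generates $H$. It suffices to prove that the subgroup $V'$ generated by $S_1$, $S_2$ and the image of $\GG$ equals $V$. Let
$$\mathcal P=\{0l0,\ 0l1: l\in L_n\}\cup\{1\}.$$
The $\GG$--conjugates of $S_1$ generate ${\rm Sym}(\mathcal P)$. Conjugating $S_2$ by this group, we find in $V'$ the transpositions $(r,\,pi)$ for all distinct $r,p\in\mathcal P$ and $i\in\{0,1\}$.

Consider any transposition $(pw,\,qw')$ of disjoint cylinders, where $p,q\in\mathcal P$. If $w$ begins with the letter $i$, choose $r\in\mathcal P\setminus\{p,q\}$. Conjugation by $(r,\,pi)$ gives a transposition of the same form with smaller $|w|+|w'|$. By symmetry and induction, $V'$ contains all these transpositions. They generate a non--trivial normal subgroup of $V$, so $V'=V$.

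Now let $m=2^n-2$. An element of $H$ of $\Sigma_n$--length at most $m$ has the form
\begin{equation}\label{form}
\Big(\prod_j g_j\theta_jg_j^{-1}\Big)g,\qquad \theta_j\in S_1\cup S_2\cup\{\sigma\},
\end{equation}
where $g$ is the value of a word $w$ of length at most $m$ in $a,b,c,d$, and the $g_j$ are values of prefixes of $w$. Let $O\subseteq\mathcal O$ be the set of images of $1^\infty$ under the values of all prefixes of $w$. For each $O'\subseteq O$, the element $(1_{O'},g)$ of the wreath product has length at most $2m+1$. Consequently there are at most $\exp(Cm^\beta)$ possible pairs $(O,g)$, and
$$k=|O|\le Cm^\beta/\log2 .$$

Let $O_\rho\subseteq L_n$ be the projection of $O$ to level $n$, and let $O_\eta$ be the set of siblings of the vertices in $O_\rho$. These are the sets of images of $\rho$ and of $\eta$ under the values of the prefixes of $w$. They are disjoint, since otherwise a word of length at most $m<2^n-1$ would take $\rho$ to $\eta$. Put
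$$\mathcal P'=\{0l0,\ 0l1: l\in O_\rho\}\cup\{1\}.$$
The vertices $\iota_p$, $p\in\mathcal P'$, are pairwise adjacent in $\Lambda$. So the conjugates of $\sigma$ and of elements of $S_1$ that occur in (\ref{form}) lie in the finite group $(\mathbb Z/2)^{\mathcal P'}\rtimes{\rm Sym}(\mathcal P')$.

The conjugates of elements of $S_2$ that occur in (\ref{form}) lie in a direct product of at most $k$ copies of ${\rm Sym}(3)$, supported on the cylinders $0l\CC$ with $l\in O_\eta$. These cylinders are disjoint from those of $\mathcal P'$, so the two finite groups commute. Thus the product in parentheses in (\ref{form}) belongs to a group which is determined by $O$ and has order at most $2^{2k+1}(2k+1)!\,6^k$.

We conclude that $|B_{\Sigma_n}(m)|\le\exp(C'm^\beta\log m)$, where $C'$ does not depend on $n$. Hence
$$\omega(H,\Sigma_n)\le\exp(C'm^{\beta-1}\log m),$$
and the right hand side tends to $1$ as $n\to\infty$.
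\end{proof}

\end{document}
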